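\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Xc}{\mathcal X}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Vc}{\mathcal V}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\cc}{\mathfrak c}
\newcommand{\1}{\mathbf 1}
\newcommand{\p}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\CB}{W_{\rm CB}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

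\title{The Cauchy-Born Rule at Low Temperature for All Stable Deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider vector valued gradient models with non-convex finite range interactions, among them mass-spring models of nonlinear elasticity. We prove that the Cauchy-Born rule holds at low temperature near every deformation at which it holds stably at zero temperature. There the free energy is smooth, analytic in the temperature and strictly quasiconvex, and the field has a Gaussian scaling limit determined by the Hessian of the free energy. For a class of analytic potentials the free energy is also analytic in the deformation. All limits exist along tori of arbitrary side length.

Stability is a lower bound on the total energy only. It replaces the pointwise convexity conditions and the null Lagrangians of earlier work. The proof combines a contour expansion based on Lipschitz truncation with a translation covariant, holomorphic renormalisation map.
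\end{abstract}

\maketitle

\section{Introduction}

Our first aim is to determine for which deformations the Cauchy-Born rule survives small thermal fluctuations. Our second aim is a renormalisation group analysis of gradient models that works on every torus and yields analyticity.

A gradient model describes a random displacement $\p:\Z^d\to\R^m$ added to a linear deformation $F$. Its energy is a sum of translates of a potential $U$ that depends on finitely many differences of the deformation. At zero temperature the Cauchy-Born rule says that $\p=0$ is the ground state, so that the elastic energy density $\CB(F)$ is the value of $U$ at the linear map $F$. At inverse temperature $\beta$ the role of $\CB$ is taken by the free energy $W_\beta$.

For uniformly convex scalar models the free energy is well understood \cite{FS,AW}. For a class of even non-convex scalar potentials at zero tilt, Buchholz, Cotar and Schweiger \cite{BCS} obtain Gaussian scaling limits at all temperatures. The low temperature theory was developed by Adams, Koteck\'y and M\"uller \cite{AKM} and by Adams, Buchholz, Koteck\'y and M\"uller \cite{ABKM}. The latter prove local strict convexity of the free energy and a Gaussian scaling limit, along subsequences of tori of side $L^n$. Hilger \cite{Hil} removed the subsequences. For scalar nearest neighbour models, Adams and Koller \cite{AK} identified the limiting covariance through the Hessian of $W_\beta$.

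These low temperature results all require that $U$ lie above a paraboloid touching it at the reference deformation. Frame indifference rules this out. In \cite{ABKM} the condition is restored by adding a discrete determinant, following \cite{FT,CDKM}. This is a discrete form of polyconvexity. It is carried out near rotations, for smooth potentials with growth of order $d$, so that harmonic springs in three dimensions are not covered.

The Cauchy-Born rule itself is a discrete form of quasiconvexity, that is, an inequality for the total energy. We show that a strict version of this inequality suffices (Theorem~\ref{T:main}). The non-strict version is necessary, and it becomes strict after an arbitrarily small change of the potential (Proposition~\ref{P:sharp}). In elasticity, any growth exponent $p>1$ is admissible in any dimension, and so are hard orientation constraints (Theorem~\ref{T:el}).

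Section~\ref{S:set} states the results and previews the proof. Section~\ref{S:stab} concerns zero temperature. Section~\ref{S:emb} turns the model into a weak perturbation of a Gaussian measure, which is analysed in Sections~\ref{S:rg} and~\ref{S:tune}. The main results are deduced in Section~\ref{S:proofs}.

\section{Setting and Main Results}\label{S:set}

\subsection{General setup}
Let $d\ge2$ and $m\ge1$. Lattice distances are measured in the maximum norm. Let $A\subset\Z^d$ be a finite set containing $0,e_1,\dots,e_d$, and put $R=\diam A$ and $\Gc=(\R^m)^{A\setminus\{0\}}$. For a field $\p$ and $F\in\R^{m\times d}$ define elements of $\Gc$ by
\[
D\p(x)=(\p(x+a)-\p(x))_a,\qquad \bar F=(Fa)_a .
\]
We write $\nabla$ for forward differences of lattice fields and $\partial$ for ordinary derivatives.

For $N\in\mathbb N$ let $T_N=(\Z/N\Z)^d$. Let $\Xc_N$ be the Euclidean space of fields $T_N\to\R^m$ with mean zero, with Lebesgue measure $d\p$. Sums and products without an index run over $x\in T_N$, and the argument $x$ is suppressed. For a Borel function $U:\Gc\to[0,\infty]$ set
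\[
Z_{\beta,N}(F,f)=\int_{\Xc_N}e^{-\beta\sum U(\bar F+D\p)+(f,\p)}\,d\p,\qquad
W_{\beta,N}(F)=-\frac{\ln Z_{\beta,N}(F,0)}{\beta N^d}.
\]
Let $\gamma^F_{\beta,N}$ be the corresponding Gibbs measure. Put
\[
W_\beta=\liminf_{N\to\infty}W_{\beta,N},\qquad \CB(F)=U(\bar F),\qquad V(z)=\min(|z|^2,|z|).
\]

\subsection{Main results for gradient models}

\begin{definition}\label{D:stable}
A deformation $F$ is \emph{stable} if $U$ is $C^2$ near $\bar F$ and there are $\omega>0$ and $U_0:\Gc\to[0,\infty)$ such that $U_0\le U$, $U_0(\bar F)=U(\bar F)$, $\ln(1+U_0)$ is uniformly continuous, and
\begin{equation}\label{stab}
\sum\big(U_0(\bar F+D\p)-U_0(\bar F)\big)\ge\omega\sum V(D\p)\qquad\text{for all $N$ and }\p\in\Xc_N .
\end{equation}
The set of stable deformations is denoted by $\Sc$.
\end{definition}

If $\ln(1+U)$ is uniformly continuous one may take $U_0=U$. Then \eqref{stab} is just the strict Cauchy-Born inequality at zero temperature. The minorant only serves to admit singular potentials.

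Let $\hat\Ac_F(p)$, $p\in[-\pi,\pi]^d$, be the symbol of $D^*\partial^2U(\bar F)D$.

\begin{theorem}\label{T:main}
The set $\Sc$ is open. For every open $\Omega$ with compact closure in $\Sc$ there are $\beta_0,c>0$ with the following properties.
\begin{enumerate}
\item[(i)] As $N\to\infty$ through all integers, $W_{\beta,N}(F)\to W_\beta(F)$ locally uniformly on $(\beta_0,\infty)\times\Omega$. The limit is $C^\infty$ in $(\beta,F)$ and real analytic in $\beta$.
\item[(ii)] As $\beta\to\infty$ we have $W_\beta\to\CB$ in $C^2(\Omega)$ and, uniformly on $\Omega$,
\[
W_\beta(F)=\CB(F)+\frac m{2\beta}\ln\frac\beta{2\pi}+\frac1{2\beta}\int\ln\det\hat\Ac_F(p)\frac{dp}{(2\pi)^d}+o(\beta^{-1}).
\]
\item[(iii)] For $\beta>\beta_0$, $F\in\Omega$ and $\phi\in C^1_c(\R^d;\R^m)$,
\[
\int\big(W_\beta(F+\partial\phi)-W_\beta(F)\big)\,dx\ge c\int V(\partial\phi)\,dx .
\]
\item[(iv)] Let $\beta>\beta_0$ and $F\in\Omega$. Let $f\in C^\infty(\R^d/\Z^d;\R^m)$ have mean zero and put $f_N(x)=N^{-(d+2)/2}f(x/N)$. Then
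\[
\lim_{N\to\infty}\E_{\gamma^F_{\beta,N}}e^{(f_N,\p)}=e^{\frac1{2\beta}(f,\mathcal Cf)},\qquad
\mathcal C^{-1}u=-\operatorname{div}\big(\partial^2W_\beta(F)\,\partial u\big).
\]
\end{enumerate}
\end{theorem}

By (ii), for large $\beta$ the free energy is uniformly convex along any subspace on which $\partial^2\CB$ is uniformly positive. The hypotheses of \cite[Theorem 2.2]{ABKM} imply that $0$ is stable and that $\partial^2\CB(0)>0$. They also imply the hypothesis of part (ii) of the next theorem, with $r=4$.

\begin{theorem}\label{T:compl}
Let $\Omega$ and $\beta_0$ be as in Theorem~\ref{T:main}, and let $U$ be finite.
\begin{enumerate}
\item[(i)] Suppose that the maps $G\mapsto U(z+\bar G)$ extend holomorphically to a complex ball around $0$ that is independent of $z$, with $|U(z+\bar G)|\le C(1+U(z))$. Then $W_\beta(F)$ is real analytic on $(\beta_0,\infty)\times\Omega$.
\item[(ii)] Suppose that $U\in C^{r+1}$ and $|\partial^jU|\le C_\eps e^{\eps U}$ for all $j\le r+1$ and $\eps>0$. Then $W_{\beta,N}\to W_\beta$ in $C^r_{\rm loc}(\Omega)$ for $\beta>\beta_0$.
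\end{enumerate}
\end{theorem}

Part (i) applies to all polynomials with positive definite leading part. The following proposition shows that the range $\Sc$ and the linear growth of $V$ are optimal up to borderline cases. We make no claim about those cases.

\begin{proposition}\label{P:sharp}
Let $U$ be finite, with $\ln(1+U)$ uniformly continuous. Consider \eqref{stab} with $U_0=U$ and $\omega=0$.
\begin{enumerate}
\item[(i)] If it fails, then $\limsup_{\beta\to\infty}W_\beta(F)<\CB(F)$.
\item[(ii)] If it holds and $U$ is $C^2$ near $\bar F$, then $F$ is stable for $U+\eps\sqrt{1+|z|^2}$ for every $\eps>0$.
\item[(iii)] If $U(z)=o(|z|)$ at infinity, then it fails unless $F$ minimises $\CB$.
\end{enumerate}
\end{proposition}

\subsection{Main results for discrete elasticity}
Let $m=d$ and $\{0,1\}^d\subset A$. Let $\mathsf d(z)$ be the distance from $z$ to $\{\bar O:O\in SO(d)\}$, and let $I$ be the identity matrix.

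\begin{theorem}\label{T:el}
Suppose that $U(\bar I)=0$, that $U$ is $C^2$ near $\bar I$, and that $U\ge c\min(\mathsf d^2,\mathsf d^p)$ for some $c>0$ and $p>1$. Then $I$ is stable. Hence Theorem~\ref{T:main} applies in a ball around $I$, and for large $\beta$ the free energy is uniformly convex on the symmetric matrices in this ball.
\end{theorem}

\subsection{Main result for abstract perturbations}
Let $Q$ be a real quadratic form on $\Gc$ and let $\Ac=D^*QD$. Assume that
\begin{equation}\label{ell}
|Q|\le\omega_0^{-1},\qquad \hat\Ac(p)\ge\omega_0|p|^2
\end{equation}
for some $\omega_0>0$. The form $Q$ itself may be indefinite. Let $\Vc=\Gc\times\R^m$ and identify $z\in\Gc$ with $(z,0)$. The second factor will carry the source $f$.

Put $r_0=(2d+3)R+2d+4$. A set is \emph{$r$-connected} if it is connected when points at distance at most $r$ are joined. A \emph{polymer} is a finite non-empty $r_0$-connected subset of $\Z^d$ or $T_N$. An \emph{activity} assigns to each polymer $X$ a complex $C^3$ function $K(X,\eta)$ of $\eta\in\Vc^X$. Given $\Theta,\delta>0$, set
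\[
\|K\|=\sup_x\sum_{X\ni x}\Theta^{|X|}\sup_\eta e^{-\delta\sum_X|\eta|^2}\max_{0\le r\le3}|\partial^rK(X,\eta)|,
\]
where multilinear forms are normed by means of the maximum norm on $\Vc^X$. Let $\mathbf E$ be the Banach space of translation invariant activities on $\Z^d$ with finite norm. On $T_N$ let
\[
\Xi(K)(\eta)=\sum_{\{X_i\}}\prod_iK(X_i,\eta),
\]
where the sum runs over families of polymers at mutual distance greater than $r_0$. The empty family contributes $1$.

Given a small $\tau>0$ and a small complex quadratic form $q$ on $\Vc$, put
\[
\Ac_q=\Ac(1-\tau\Ac)^{-1}-D^*qD .
\]
Let $\E^q$ denote integration against the normalised complex measure proportional to $e^{-\frac12(\p,\Ac_q\p)}d\p$ on $\Xc_N$. Note that $\Ac_0^{-1}=\Ac^{-1}-\tau$. Finally, let $\|\eta\|_N^2=\sum_{|\alpha|\le d+1}N^{2|\alpha|}\sum|\nabla^\alpha\eta|^2$.

\begin{theorem}\label{T:abs}
There are $\tau,\delta,\Theta,\varrho,a,C>0$, depending only on $d,m,A,\omega_0$, and holomorphic maps $e,\ell,q$ on $\{K\in\mathbf E:\|K\|<\varrho\}$ with the following properties. Their values are numbers, linear forms on $\Vc$ and quadratic forms on $\Vc$, respectively. They are real for real $K$, and $|e|+|\ell|+|q|\le C\|K\|$.

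Let $N\ge8r_0$. Let $K^N$ be any activity on $T_N$ that agrees with $K$ on polymers of diameter less than $N/4$, and suppose that $\eps=\max(\|K\|,\|K^N\|)<\varrho$. Then for all $\eta:T_N\to\Vc$,
\begin{equation}\label{rep}
\E^q\Big[e^{-\frac12\sum q(\eta+D\p)}\,\Xi(K^N)(\eta+D\p)\Big]=e^{N^de+\sum\ell(\eta)}(1+\mathfrak r),\qquad
|\mathfrak r|\le C\eps N^{-a}e^{C\|\eta\|_N^2}.
\end{equation}
\end{theorem}

\subsection{Informal preview and origin of the ideas}
Condition \eqref{stab} says nothing about the energy of a single site. It applies only to regions in which the field can be replaced by one with a moderate gradient. Our contours are such regions. They come from Lipschitz truncation \cite{AF}, with a level selected by the pigeonhole principle as in \cite{DMS}. Level sets of maximal functions would give contours that interact at long range. We use instead a lattice version of the stable allocation of Hoffman, Holroyd and Peres \cite{HHP}, for which the interaction is purely hard-core. After the field inside each contour has been integrated out, only a small perturbation with arbitrarily weak Gaussian growth remains. This reduction is the main new step.

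The proof of Theorem~\ref{T:abs} follows the strategy of Brydges and Yau \cite{BY,Bry}. Analyticity for the dipole gas goes back to \cite{GK,BY}. The recursive large field regulator, the growing field scale and the fine-tuning are adapted from \cite{ABKM}. The finite range decomposition uses polynomials as in \cite{Bau} and the mixing of scales of \cite{Buc}. The comparison with an infinite volume flow is as in \cite{BS,Hil}, and the identification of the Hessian through a small tilt is as in \cite{AK}. Unlike in \cite{ABKM}, polymers are never reblocked. This keeps full translation invariance and allows arbitrary $N$.

\section{Stability and Discrete Nonlinear Elasticity}\label{S:stab}

\begin{lemma}\label{L:stab}
Let $F_0$ be stable. One can choose $U_0$ and $r_*>0$ such that $U_0=U$ is $C^2$ near the closed ball $\bar B_{r_*}(\bar F_0)$ and, for all $N$, all $z:T_N\to\bar B_{r_*}(\bar F_0)$ and all $w:T_N\to\R^m$,
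\begin{equation}\label{stab2}
\sum\big(U_0(z+Dw)-U_0(z)-\partial U_0(z)Dw\big)\ge\frac\omega4\sum V(Dw).
\end{equation}
In particular, $\Sc$ is open.
\end{lemma}

\begin{proof}
Replace $U_0$ by $\chi U+(1-\chi)U_0$, where $\chi$ is a cut-off near $\bar F_0$. This preserves all hypotheses, and now $U_0=U$ is $C^2$ near $\bar B_{2r}(\bar F_0)$ for some $r\le1$. Let $\mathcal R(z,b)=U_0(z+b)-U_0(z)-\partial U_0(z)b$. We claim that if first $\theta\in(0,\frac12)$ and then $r_*$ are chosen small, then
\[
\mathcal R(z,b)\ge(1-\theta)\mathcal R(\bar F_0,b)-\tfrac\omega4V(b)\qquad\text{for }|z-\bar F_0|\le r_*,\ b\in\Gc .
\]
For $|b|\le r$ this follows from the boundedness and uniform continuity of $\partial^2U$. For $|b|>r$ we use the inequality $1+U_0(z+b)\ge(1-\theta)(1+U_0(\bar F_0+b))$, valid for small $r_*$. It gives
\[
\mathcal R(z,b)\ge(1-\theta)\mathcal R(\bar F_0,b)-C(\theta+r_*)(1+|b|),
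\]
and $1+|b|\le2r^{-2}V(b)$. This proves the claim. Now sum over $x$ and use \eqref{stab} together with $\sum Dw=0$.
\end{proof}

By embedding into a large torus, \eqref{stab2} also holds for finitely supported $w$ on $\Z^d$. We will often use that $V(a+b)\le4V(a)+4V(b)$.

\begin{proof}[Proof of Proposition~\ref{P:sharp}]
(i) Let $\p_0\in\Xc_M$ have energy below $M^d\CB(F)$. For $N\in M\mathbb N$ restrict the integral to fields that are, up to a constant, within $\eps$ of $\p_0$ at each site. Let $N\to\infty$, then $\beta\to\infty$, then $\eps\to0$.

(ii) The function $\sqrt{1+|z|^2}$ exceeds its tangent plane at $\bar F$ by at least $cV(z-\bar F)$.

(iii) Let $\CB(F')<\CB(F)$. Extend $x\mapsto(F'-F)x$ periodically from $\{1,\dots,M\}^d$. This field has energy $M^d\CB(F')+M^{d-1}o(M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:el}]
We may assume $p<2$, and we take $U_0=c\min(\mathsf d^2,\mathsf d^p)$. We use the rigidity estimate of Conti, Dolzmann and M\"uller \cite[Theorem 1.1]{CDM}. It states that if $u\in W^{1,1}$ on a cube and $\dist(\partial u,SO(d))=g_1+g_2$, then $\partial u=O+G_1+G_2$ with a constant $O\in SO(d)$ and with $\|G_1\|_p\le C\|g_1\|_p$, $\|G_2\|_2\le C\|g_2\|_2$. By scaling, $C$ does not depend on the cube.

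Let $u$ be the piecewise affine interpolation of $x+\p(x)$ on $(0,N)^d$, for the standard triangulation of the unit cells. On the cell at $x$ we have $\dist(\partial u,SO(d))\le C\mathsf d(\bar I+D\p(x))$. Let $g_1$ be the restriction of $\dist(\partial u,SO(d))$ to the set where it exceeds $1$, and let $g_2$ be the rest. Since $\partial u$ has mean $I$, subtracting the means of $G_1$ and $G_2$ lets us take $O=I$. Then
\[
\sum V(D\p)\le C\int V(\partial u-I)\le C\big(\|G_1\|_p^p+\|G_2\|_2^2\big)\le C\sum U_0(\bar I+D\p).
\]
Thus $I$ is stable. The lower bound on $U$ shows that $\partial^2\CB(I)$ is positive on symmetric matrices, so the last claim follows from Theorem~\ref{T:main}(ii).
\end{proof}

\begin{example}
Let $A=\{0,1\}^d$ and $z_0=0$. Put $U(z)=\sum_{a,b\in A}(|z_a-z_b|-|a-b|)^2$ if $\det(z_{e_1},\dots,z_{e_d})>0$, and $U(z)=\infty$ otherwise. On $\{\det\ge0\}$ the spring energy vanishes only at rotations. It grows quadratically, and the fully braced cell is infinitesimally rigid. Hence $U\ge c\,\mathsf d^2$, and Theorem~\ref{T:el} applies in every dimension.
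\end{example}

\begin{example}
Stability does not require polyconvexity. There is a quadratic form $Q_S$ on $\R^{3\times3}$ with $Q_S(a\otimes p)\ge c|a|^2|p|^2$ that cannot be made non-negative by adding $2\times2$ minors \cite{Ser}. With $A=\{0,1,2\}^3$ let
\[
U(D\p)=Q_S(\nabla\p)+M|\nabla^2\p|^2+|D\p|^4+C .
\]
The quadratic part has symbol at least $c|p|^2-C'|p|^3+cM|p|^4$, so $0$ is stable for large $M$. However, no combination of minors added to $\CB$ makes $0$ a minimum.
\end{example}

\section{Embedding of the Initial Perturbation}\label{S:emb}

\subsection{Statement}
Let $F_0,U_0,r_*$ be as in Lemma~\ref{L:stab}, and let $|\bar F-\bar F_0|\le r_*/2$. All constants below are uniform in $F$. By \eqref{stab2}, the form $Q=\partial^2U(\bar F)$ satisfies $\sum Q(Dw)\ge\frac\omega2\sum|Dw|^2$ and hence \eqref{ell}. Let $\tau,\delta,\Theta$ be the constants of Theorem~\ref{T:abs}.

We perturb the Boltzmann factor by a complex Borel function $P$ on $\Gc$, normed by $\|P\|_\beta=\sup|P|e^{(\beta-1)U_0}$. Define
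\[
b(z)=(e^{-\beta U}+P)(\bar F+z/\sqrt\beta)\,e^{\beta U(\bar F)+\sqrt\beta\,\partial U(\bar F)z},\qquad
\Zc_N(P,G,f)=\int_{\Xc_N}e^{(f,\p)}\prod b(\bar G+D\p)\,d\p .
\]
A change of scale gives
\begin{equation}\label{scale}
Z_{\beta,N}(F+G/\sqrt\beta,\sqrt\beta f)=\beta^{-m(N^d-1)/2}e^{-N^d(\beta U(\bar F)+\sqrt\beta\,\partial U(\bar F)\bar G)}\Zc_N(0,G,f).
\end{equation}
The same identity holds for general $P$ if $e^{-\beta U}$ is replaced by $e^{-\beta U}+P$ on the left. By Taylor's formula,
\begin{equation}\label{loc}
b\,e^{Q/2}\to1\quad\text{locally uniformly as $\beta\to\infty$ and }\|P\|_\beta\to0 .
\end{equation}
Let $Z_N^Q=\int_{\Xc_N}e^{-\frac12(\p,\Ac\p)}d\p$.

\begin{proposition}\label{P:emb}
There are constants $c>0$ and $C_r$, with $C_0=1$, such that the following holds. For every $\eps>0$ there are $\beta_0,\eps_1>0$ and, for $\beta\ge\beta_0$ and $\|P\|_\beta<\eps_1$, activities $K_P\in\mathbf E$ with these properties.
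\begin{enumerate}
\item[(a)] For $|\bar G|\le1$ the activity $K_{P,G}=K_P(\cdot,\cdot+\bar G)$ is holomorphic in $P$, real for real $P$, and smooth in $G$, with $\|\partial_G^rK_{P,G}\|\le C_r\eps$.
\item[(b)] Let $N\ge8r_0$, $|\bar G|\le1$ and $f\in\Xc_N$ with $|f|_\infty\le c/N$. There is an activity $K^N$ on $T_N$ that agrees with $K_P$ on polymers of diameter less than $N/4$, such that $K^N$ and $K^N(\cdot,\cdot+\bar G)$ have norm at most $\eps$ and
\[
\Zc_N(P,G,f)=Z_N^Q\,e^{-\frac12N^dQ(\bar G)+\frac\tau2(f,f)}\,\E^0\big[e^{(f,\p)}\,\Xi(K^N)(\bar G+\tau Df+D\p,f)\big].
\]
\end{enumerate}
\end{proposition}

The proof occupies the rest of this section. We work on $\Z^d$ and $T_N$ simultaneously. The parameters $\kappa,j_*,\rho,\lambda$ introduced below are chosen in this order, and $\beta_0,\eps_1$ are chosen last.

\subsection{An energy estimate}
Let $V_\beta(z)=\min(|z|^2,\sqrt\beta|z|)$. For a finite set $Y$ put $Y^+=Y-A$, and let $\mathcal W_Y$ be the space of fields supported in $Y$. If $Y=T_N$ we also require $w(0)=0$. For $w\in\mathcal W_Y$ the field $Dw$ vanishes outside $Y^+$.

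\begin{lemma}\label{L:energy}
There are $c_1,C>0$ such that the following holds for $1\le t\le c_1\sqrt\beta$ and $\|P\|_\beta\le1$. If $|\eta|\le t$ on $Y^+$, $w\in\mathcal W_Y$ and $\zeta=\eta+Dw$, then
\[
\prod_{Y^+}|b(\zeta)|\le\exp\Big(-c_1\sum_{Y^+}V_\beta(\zeta)-\sum_{Y^+}|Dw|+Ct^2|Y|\Big).
\]
\end{lemma}

\begin{proof}
Let $\tilde U(z)=\beta\mathcal R(\bar F,z/\sqrt\beta)$, with $\mathcal R$ as in the proof of Lemma~\ref{L:stab}. Then
\[
|b(z)|\le2e^{-\tilde U(z)+U_0(\bar F+z/\sqrt\beta)}\le e^{-(1-1/\beta)\tilde U(z)+C+C|z|}.
\]
Apply \eqref{stab2} to $w/\sqrt\beta$, with $z=\bar F+\eta/\sqrt\beta$ on $Y^+$. Since $|\tilde U(\eta)|\le Ct^2$ and $|\partial\tilde U(\eta)|\le Ct$, we obtain
\[
\prod_{Y^+}|b(\zeta)|\le\exp\sum_{Y^+}\Big(-\frac\omega8V_\beta(Dw)+Ct^2+Ct|Dw|\Big).
\]
To conclude, use that $t|z|\le\theta V_\beta(z)+t^2/\theta$ whenever $t\le\theta\sqrt\beta$, and that $V_\beta(\zeta)\le4V_\beta(Dw)+4t^2$.
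\end{proof}

\subsection{Contours}
Enumerate $\Z^d$ as $a_0=0,a_1,a_2,\dots$ with non-decreasing norms. Let $\nu$ be a finitely supported function with values in $\mathbb N_0$. At time $t=0,1,\dots$, every site $x$ that owns fewer than $\nu(x)$ sites \emph{visits} $x+a_t$, and takes it if it has no owner yet. Different sites visit different points at a given time, so there are no conflicts. Let $\mathsf S(\nu)$ be the set of sites that are eventually taken.

\begin{lemma}\label{L:alloc}
\begin{enumerate}
\item[(a)] $\operatorname{supp}\nu\subset\mathsf S(\nu)$ and $|\mathsf S(\nu)|\le\sum_x\nu(x)$.
\item[(b)] If $\nu\le\nu'$, then $\mathsf S(\nu)\subset\mathsf S(\nu')$.
\item[(c)] Let $\nu$ be supported in a union of sets $\Gamma_i$ at mutual distance greater than $1$. Then $\mathsf S(\nu)=\bigcup_i\Gamma_i$ if and only if $\mathsf S(\nu\1_{\Gamma_i})=\Gamma_i$ for all $i$.
\item[(d)] On $T_N$ let $\eta=\bar G+D\p$ with $|\bar G|\le1\le\lambda$, and let $\nu=\lfloor|\eta|/\lambda\rfloor$. Then there is $w\in\mathcal W_{\mathsf S(\nu)}$ with $|\eta-Dw|\le C_*\lambda$, where $C_*=C_*(d,m,A)\ge1$.
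\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is clear. For (b) we show by induction on time that the taken set and all remaining demands for $\nu$ are dominated by those for $\nu'$. A site that makes a visit for $\nu$ also makes it for $\nu'$, and afterwards the visited point is taken in both processes. If the visit succeeds for $\nu'$, then it succeeds for $\nu$. Hence both comparisons persist.

For (c), note that the points visited by $x$ form a $1$-connected subset of $\mathsf S(\nu)$ containing $x$. Under either condition, the sites of $\Gamma_i$ therefore visit only $\Gamma_i$. So the joint process and the separate processes coincide.

For (d), lift the process periodically to $\Z^d$ and put $u(x)=Gx+\p(x)$. Let $y\notin\mathsf S(\nu)$. No site visits $y$, so every $x$ meets its demand within distance $|x-y|$ of itself. Thus $\sum_{|x-y|\le r}\nu(x)\le(4r+1)^d$, and the mean of $|Du|$ over any cube centred at $y$ is at most $C\lambda$. By the Poincar\'e inequality and summation over dyadic radii, the mean of $|u-u(y)|$ over the cube of radius $r$ is at most $C\lambda r$.

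Comparing two overlapping cubes shows that $u$ is $C\lambda$-Lipschitz outside $\mathsf S(\nu)$. Define componentwise
\[
\psi(x)=\min_{y\notin\mathsf S(\nu)}\big(u(y)+2C\lambda|x-y|\big).
\]
Then $w=u-\psi$ is periodic and has the required properties. If $\mathsf S(\nu)=T_N$, take $w=\p-\p(0)$.
\end{proof}

Let $\lambda_j=2^j\lambda$ for $0\le j\le j_*$. For a $\Gc$-valued field $\eta$ put $\nu_j=\lfloor|\eta|/\lambda_j\rfloor$. A \emph{contour} is a triple $\cc=(\Gamma,j,Y)$, where $\Gamma$ is finite, non-empty and $R$-connected, $1\le j\le j_*$, and $Y\subset\Gamma$. Let $\chi_\cc(\eta)$ be the indicator function of the following conditions.
\begin{enumerate}
\item[(C1)] $\mathsf S(\nu_0\1_\Gamma)=\Gamma$, and $|\eta|<\lambda$ on $\Gamma^+\setminus\Gamma$.
\item[(C2)] $j$ is the least minimiser of $\lambda_i^2|\mathsf S(\nu_i\1_\Gamma)|$ over $1\le i\le j_*$, and $Y=\mathsf S(\nu_j\1_\Gamma)$.
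\item[(C3)] There is $w\in\mathcal W_Y$ with $|\eta-Dw|\le C_*\lambda_j$ on $Y^+$.
\end{enumerate}
This function depends only on $\eta|_{\Gamma^+}$. If $\chi_\cc(\eta)=1$ and $\lambda_{j_*}\le\sqrt\beta$, then
\begin{equation}\label{size}
\lambda^2|\Gamma|\le\sum_\Gamma V_\beta(\eta),\qquad
\lambda_j^2|Y|\le\frac2{j_*}\sum_\Gamma V_\beta(\eta),\qquad
|\eta|<\lambda_j\ \text{ on }\Gamma^+\setminus Y .
\end{equation}
All three bounds follow from Lemma~\ref{L:alloc}(a). For the second one we also use
\[
\sum_i\lambda_i^2\nu_i\le|\eta|\sum_{i:\,\lambda_i\le|\eta|}\lambda_i\le2V_\beta(\eta).
\]

For $\eta=\bar G+D\p$ on $T_N$ we have the partition of unity
\begin{equation}\label{unity}
1=\sum_{\{\cc_i\}}\ \prod_i\chi_{\cc_i}(\eta)\prod_{x\notin\bigcup_i\Gamma_i^+}\1_{|\eta(x)|<\lambda},
\end{equation}
where the sum runs over families with $\dist(\Gamma_i,\Gamma_{i'})>R$ for $i\ne i'$. Indeed, in a non-zero term the $\Gamma_i$ must be the $R$-components of $\mathsf S(\nu_0)$, by Lemma~\ref{L:alloc}(c). Conversely, these components satisfy (C1), and (C2) determines $j$ and $Y$. By (b) and (c), $\mathsf S(\nu_j)$ is the union of the sets $\mathsf S(\nu_j\1_{\Gamma_i})\subset\Gamma_i$. Hence (C3) holds with the restriction to $Y$ of the field given by (d) at level $\lambda_j$.

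\subsection{Integration inside the contours}
For a contour $\cc$ and a complex linear form $v$ on $\mathcal W_Y$ with $|v(w)|\le\sum_{Y^+}|Dw|$, define
\begin{equation}\label{weight}
K_\cc(\eta,v)=\frac{\int_{\mathcal W_Y}\chi_\cc(\eta+Dw)\prod_{\Gamma^+}b(\eta+Dw)\,e^{v(w)}\,dw}{\int_{\mathcal W_Y}e^{-\frac12\sum_{\Gamma^+}Q(\eta+Dw)+v(w)}\,dw}.
\end{equation}
This quotient is unchanged if $\eta$ is replaced by $\eta+Dw$ with $w\in\mathcal W_Y$.

\begin{lemma}\label{L:peierls}
For every $\kappa\in(0,c_1]$ there is $j_*$ with the following property. Given $\rho>0$, if $\lambda$ is large, and then $\beta$ is large and $\|P\|_\beta$ is small, then
\[
|K_\cc(\eta,v)|\le\rho^{|\Gamma^+|}e^{\kappa\sum_{\Gamma^+}|\eta|^2}\qquad\text{for all }\cc,\eta,v .
\]
\end{lemma}

\begin{proof}
Suppose that the numerator is non-zero. The sites of $\Gamma^+\setminus Y^+$ contribute factors $b(\eta)e^{Q(\eta)/2}$, each of modulus at most $2$ by \eqref{loc} and \eqref{size}. We bound the remaining quotient in terms of $\Ec_{\rm out}=\sum_{\Gamma^+\setminus Y^+}V_\beta(\eta)$. This quantity has the same invariance as $K_\cc$. By (C3) we may therefore assume that $|\eta|\le C_*\lambda_j$ on $Y^+$.

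For real $v$ the denominator is at least $e^{-C\lambda_j^2|Y|}$, as one sees by restricting to $|w|_\infty\le1$. An imaginary part of $v$ multiplies its modulus by $\exp(-\frac12\operatorname{Var}(\operatorname{Im}v))$, the variance being taken under the Gaussian measure on $\mathcal W_Y$. This variance is at most $C|Y|$, because $|v(w)|^2\le C|Y|\sum Q(Dw)$.

Put $\zeta=\eta+Dw$, $\Ec_{\rm in}=\sum_{Y^+}V_\beta(\zeta)$ and $\Ec=\Ec_{\rm in}+\Ec_{\rm out}$. By Lemma~\ref{L:energy} the quotient is at most
\[
\int_{\mathcal W_Y}\chi_\cc(\zeta)\exp\big(-c_1\Ec_{\rm in}+C\lambda_j^2|Y|\big)\,dw,
\]
where $C$ does not depend on $\lambda$ or $j_*$. Choose $j_*\ge4C/\kappa$. By \eqref{size}, applied to $\zeta$, the exponent is at most
\[
-\kappa\Ec_{\rm in}+\frac\kappa2\Ec=\kappa\Ec_{\rm out}-\frac\kappa2\Ec\le\kappa\Ec_{\rm out}-\frac\kappa4\lambda^2|\Gamma|-\frac\kappa4\Ec_{\rm in}.
\]
Take a nearest neighbour spanning forest of $Y$ rooted at sites where $w$ vanishes, and use the increments of $w$ along its edges as variables. This gives $\int e^{-\kappa\Ec_{\rm in}/4}dw\le C_\kappa^{|Y|}$. Hence
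\[
|K_\cc(\eta,v)|\le\big(C_\kappa e^{-\kappa\lambda^2/4}\big)^{|\Gamma|}e^{\kappa\Ec_{\rm out}},
\]
and it remains to take $\lambda$ large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:emb}]
\emph{Step 1: the source.} Fix $\sigma\in C_c^\infty(\R^m;\R^m)$ with $|\sigma|\le\frac12$ that equals the identity near $0$. Let $n_Y=\diam Y+1$. On $\Z^d$, and on $T_N$ if $\diam Y<N/4$, we make $K_\cc$ a function of a $\Vc$-valued field $(\eta,y)$ by taking
\[
v(w)=n_Y^{-1}\sum_Y\sigma(n_Yy)\cdot w .
\]
We have $\sum_Y|w|\le n_Y\sum_{Y^+}|\nabla_1w|$. So Lemma~\ref{L:peierls} still applies if the vectors $\sigma(n_Yy)$ are replaced by arbitrary complex vectors of length at most $1$. By Cauchy's estimate, $r$ derivatives in $y$ cost a factor $C_rn_Y^r$.

For larger $Y\subset T_N$ we take $v(w)=(f,w)$, independently of $y$. This is admissible for small $c$, by the $\ell^1$ Poincar\'e inequality on $T_N$. In both cases $v(w)=(f,w)$ when $y=f$.

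\emph{Step 2: polymers.} Insert \eqref{unity} into $\Zc_N$. The sets $\Gamma_i^+$ are disjoint, so the factors belonging to sites outside $\Gamma_i^+$ are invariant under translations of $\p$ by $\mathcal W_{Y_i}$. We integrate over these translations first, one contour at a time. This shows that $\chi_{\cc_i}\prod_{\Gamma_i^+}b$ may be replaced by $K_{\cc_i}\prod_{\Gamma_i^+}e^{-Q/2}$ without changing the integral.

At each remaining site write $\1_{|z|<\lambda}b(z)=e^{-Q(z)/2}(1+k(z))$. By \eqref{loc} our choice of parameters also ensures $|k(z)|\le\rho e^{\kappa|z|^2}$. Expand the product over these sites, and group the selected sites and the sets $\Gamma_i^+$ into $r_0$-components. We obtain
\[
\Zc_N(P,G,f)=e^{-\frac12N^dQ(\bar G)}\int_{\Xc_N}e^{-\frac12(\p,\Ac\p)+(f,\p)}\,\Xi(K')(\bar G+D\p,f)\,d\p .
\]
Here $K'(X)$ is the sum of the products of weights over all admissible ways to tile $X$ by sites and sets $\Gamma^+$. There are at most $(3j_*)^{|X|}$ terms, so
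\[
|\partial_y^rK'(X,\eta,y)|\le C_r|X|^{2r}(3j_*\rho)^{|X|}e^{\kappa\sum_X|\eta|^2}.
\]
For $\diam X<N/4$ the definitions on $T_N$ and on $\Z^d$ agree.

\emph{Step 3: smoothing.} So far $K'$ is only measurable in $\eta$. Let $\xi$ be a field of independent standard normal variables. Let $\Pi_X$ be the orthogonal projection of $\Gc^X$ onto the restrictions of the fields $D\psi$, where $\psi$ is a field on $\Z^d$ or $T_N$, respectively. Define $K_P$ and $K^N$ by
\[
(X,\eta,y)\longmapsto\E\,K'\big(X,\bar G+\Pi_X(\eta-\bar G)+\sqrt\tau D\xi,\,y\big).
\]
On $\Z^d$, and for $\diam X<N/4$, we have $\Pi_X\bar G=\bar G$. There the definition does not involve $G$, and the two activities agree. The projection has no effect on $\eta=\bar G+D\psi$. The identity in (b) now follows from $\Ac^{-1}=\Ac_0^{-1}+\tau$, a shift of $\xi$ by $\sqrt\tau f$, and the independence of $D\xi$ on distinct polymers of a family.

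If $|\eta'|_\infty\le1$, then $\Pi_X\eta'=D\psi$ on $X$ for some $\psi$ with $\|\psi\|_2\le C|X|^2$. To see this, let $\psi$ vanish outside $X+A$ and at one point of each connected union of overlapping sets $x+A$, $x\in X$. Thus derivatives in $\eta$ can be moved onto the Gaussian density of $\xi$. For small $\kappa$, the Cauchy-Schwarz inequality bounds the $r$-th derivatives of both activities by
\[
C_r|X|^{2r}(Cj_*\rho)^{|X|}e^{3\kappa\sum_X|\eta|^2}.
\]
At most $C^n$ polymers of size $n$ contain a given site. Choosing $\kappa\le\delta/6$ and then $\rho$ small gives all norm bounds and the smoothness in $G$. Finally, each $K_P(X,\eta,y)$ is a polynomial in $P$, so the bounded map $P\mapsto K_{P,G}$ is holomorphic.
\end{proof}

\section{Description of the Multiscale Analysis}\label{S:rg}

In this section and the next we prove Theorem~\ref{T:abs}. The parameters $\delta,h,L,\Theta$ are chosen in this order, and $L$ is a power of $2$. In this section, constants $C,c$ do not depend on $L$ or $\Theta$ unless indicated. No constant depends on $k$ or $N$. Put $r_k=r_0L^k$. On $T_N$ the last scale $n$ is the largest integer with $r_n\le N/4$.

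\subsection{Finite range decompositions}
Let $s=2d+2$.

\begin{lemma}\label{L:frd}
There is $\tau>0$ such that, for small complex $q$, we have $\hat\Ac_q(p)^{-1}=\sum_{k\ge0}(\hat C_k+\hat\Delta_k^q)(p)$ for $p\neq0$. Here $C_k$ and $\Delta_k^q$ are symmetric convolution operators of range at most $sRL^{k+1}$. The $C_k$ are real, the $\Delta_k^q$ are holomorphic in $q$, and
\begin{gather}
\sum_{j\ge k}\hat C_j(p)\le C|p|^{-2}(1+L^k|p|)^{-2s},\label{up}\\
\hat C_k(p)\ge c_LL^{2k}(1+L^k|p|)^{-2s-4},\qquad
|\hat\Delta_k^q(p)|\le C_{L,r}|q|L^{2k}(1+L^k|p|)^{-r}\quad\text{for all }r.\label{low}
\end{gather}
\end{lemma}

\begin{proof}
Write a spectral value of $\Ac$ as $t=\|\Ac\|\sin^2\theta$ with $0\le\theta\le\pi/2$. For the eigenvalues of $\hat\Ac(p)$ the angle $\theta$ is comparable to $|p|$. The function
\[
P_k(t)=\Big(\frac{\sin L^k\theta}{L^k\sin\theta}\Big)^{2s}=\prod_{1\le 2^i<L^k}\cos^{2s}(2^i\theta)
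\]
is a polynomial in $t$ of degree less than $sL^k$. It decreases in $k$, and $P_k\le C(1+L^k\theta)^{-2s}$. Hence the $B_k=(P_k-P_{k+1})/t$ are non-negative polynomials with sum $1/t$. If $L^k\theta\le\pi/2$, then $B_k\ge P_k\sin^2(L^k\theta)/t\ge cL^{2k}$.

Choose $\tau$ with $4\tau\le B_0$, let $\vartheta=L^{-2s-1}$, and put
\[
C_k=(1-\vartheta)\sum_{i\le k}\vartheta^{k-i}B_i(\Ac)-\tau\1_{k=0}.
\]
Then $\sum_kC_k=\Ac_0^{-1}$ and $\sum_{j\ge k}C_j\le\sum_{i\le k}\vartheta^{k-i}P_i(\Ac)\Ac^{-1}$, which gives \eqref{up}. For the lower bound keep only the largest $i\le k$ with $L^i\theta\le\pi/2$, and note that $L^{k-i}\le L(1+L^k\theta)$.

The symbol $\hat\Ac_q^{-1}-\hat\Ac_0^{-1}$ has derivatives of order $r$ bounded by $C_r|q||p|^{-2-r}$. A dyadic partition in $p$ and integration by parts show that
\[
\mathfrak g(x)=\int(e^{ip\cdot x}-1)(\hat\Ac_q^{-1}-\hat\Ac_0^{-1})\frac{dp}{(2\pi)^d}
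\quad\text{satisfies}\quad|\nabla^\alpha\mathfrak g(x)|\le C_\alpha|q|(1+|x|)^{2-d-|\alpha|}
\]
for $|\alpha|\ge1$. Let $\chi$ be smooth, supported in $[-1,1]^d$ and equal to $1$ near $0$. Put $\mathfrak g_0=0$, put $\mathfrak g_k(x)=\chi(x/L^k)(\mathfrak g(x)-\mathfrak g(L^ke_1))$ for $k\ge1$, and let $\Delta_k^q=\mathfrak g_{k+1}-\mathfrak g_k$.

For $k\ge1$ this kernel is constant on $\{|x|\le cL^k\}$. Therefore $|\nabla^\alpha\Delta_k^q|\le C_{L,\alpha}|q|L^{k(2-d-|\alpha|)}$ for all $k$ and all $\alpha$, and summation by parts gives the bound on $\hat\Delta_k^q$. The series $\sum_k|p||\hat\Delta_k^q(p)|$ is integrable, and $\nabla\mathfrak g_k\to\nabla\mathfrak g$ pointwise. Hence $\sum_k\hat\Delta_k^q=\hat\Ac_q^{-1}-\hat\Ac_0^{-1}$. Finally, replace $\Delta_k^q$ by its symmetric part.
\end{proof}

Let $\E_k^q$ denote integration over a field $\p$ against the complex Gaussian measure with covariance $C_k+\Delta_k^q$, and write $\xi=D\p$. On $\Z^d$ only finite dimensional marginals are used. These integrals factorise over sets at distance greater than $(s+1)RL^{k+1}$.

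On $T_N$ we use the periodised kernels. At the last scale $k=n$ we add all terms with $k>n$ to the non-zero Fourier modes. Since these modes satisfy $L^n|p|\ge c_L$, the bounds \eqref{up} and \eqref{low} persist. Integrating successively with $\E_0^q,\dots,\E_n^q$ reproduces $\E^q$ on functions of $D\p$.

Let $|X|_k$ be the least number of translates of $\{1,\dots,L^k\}^d$ needed to cover $X$. A \emph{cut-off for $X$} is a function $\chi$ that equals $1$ within distance $r_k$ of $X$, has support of size at most $C|X|_kL^{kd}$, and satisfies $|\nabla^\alpha\chi|\le C_\alpha L^{-k|\alpha|}$. Such a function is obtained by mollifying an indicator function.

\begin{lemma}\label{L:dens}
For $|q|\le c_L$, the marginal of $\E_k^q$ on $X+A$ has a density $\mathfrak p_X$ with respect to that of $\E_k^0$. It is holomorphic in $q$, and $\E_k^0|\mathfrak p_X|^2\le4^{|X|_k}$.
\end{lemma}

\begin{proof}
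Let a prime denote restriction of a kernel to $X+A$, and put $S=C_k'^{-1/2}\Delta_k^{q\,\prime}C_k'^{-1/2}$. By \eqref{low}, $\|S\|\le C_L|q|$. Gaussian integration gives
\[
\E_k^0|\mathfrak p_X|^2=|\det(1+S)|^{-1}\det\big(1-2\operatorname{Re}(S(1+S)^{-1})\big)^{-1/2}\le e^{C\|S\|_1},
\]
where $\|\cdot\|_1$ is the trace norm.

Let $B$ be the operator with symbol $L^{2k}(1+L^k|p|)^{-2s-d-5}$. The real and imaginary parts of $\Delta_k^q$ lie between $\pm C_L|q|B$, so $\|S\|_1\le C_L|q|\tr(C_k'^{-1}B')$. Let $\zeta$ be a Gaussian field with covariance $B$, and let $\chi$ be a cut-off for $X$. The form $C_k'^{-1}$ is the minimum of the form $C_k^{-1}$ over all extensions. Therefore
\[
\tr(C_k'^{-1}B')\le\E(\chi\zeta,C_k^{-1}\chi\zeta)\le C_L\sum_{|\alpha|\le s+2}L^{2k(|\alpha|-1)}\E\|\nabla^\alpha(\chi\zeta)\|_2^2\le C_L|X|_k .
\]
In the last step we used $\E|\nabla^\alpha\zeta(x)|^2\le CL^{k(2-d-2|\alpha|)}$.
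\end{proof}

\subsection{Polymers}
A \emph{$k$-polymer} is a finite non-empty $r_k$-connected set. It is \emph{small} if $|X|_k=1$, and \emph{large} otherwise. For an activity on $k$-polymers, $\Xi_k$ is defined like $\Xi$, with $r_k$ in place of $r_0$. If $L\ge8(r_0+1)$, then
\begin{equation}\label{geo}
|X|_{k+1}\le\tfrac12|X|_k\qquad\text{for large $k$-polymers }X .
\end{equation}
Indeed, there is a walk through all cubes of an optimal cover that has fewer than $2|X|_k$ vertices and steps of length at most $(r_0+1)L^k$. Eight consecutive cubes fit into one cube of side $L^{k+1}$. Hence $|X|_{k+1}\le\lceil|X|_k/4\rceil$.

\subsection{The large field regulator}
Let $\delta_k=4^{-k}\delta$ and
\[
M_k^X(\eta)=\sum_{|\alpha|\le d+1}L^{2k|\alpha|}\sum_{x:\,\dist(x,X)\le L^k}|\nabla^\alpha\eta(x)|^2 .
\]
We write $M_k$ if $X$ is the whole lattice. Define quadratic forms by $g_0^X=\delta M_0^X$ and
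\begin{gather*}
\tilde g_k^X=g_k^X+\delta_kM_k^X,\qquad
g_{k:k+1}^X(\eta)=\sup_\p\big(\tilde g_k^X(\eta+D\p)-\tfrac14(\p,C_k^{-1}\p)\big),\\
g_{k+1}^X=g_{k:k+1}^X+\delta_kM_{k+1}^X .
\end{gather*}
They are non-negative and increasing in $X$.

\begin{lemma}\label{L:reg}
If $\delta$ is small, independently of $L$, then the following hold.
\begin{enumerate}
\item[(a)] $\tilde g_k^X\le g_{k:k+1}^X\le14\delta M_k$.
\item[(b)] $g_k^{X\cup X'}=g_k^X+g_k^{X'}$ if $\dist(X,X')>r_k$.
\item[(c)] $\E_k^0\big[|\mathfrak p_X|e^{\tilde g_k^X(\eta+\xi)}\big]\le4^{|X|_k}e^{g_{k:k+1}^X(\eta)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Unrolling the recursion gives
\[
g_{k:k+1}^X(\eta)\le\sup_{\p_0,\dots,\p_k}\sum_{j\le k}\Big(5\delta_jM_j\big(\eta+D(\p_j+\dots+\p_k)\big)-\tfrac14(\p_j,C_j^{-1}\p_j)\Big).
\]
By \eqref{up} and the Cauchy-Schwarz inequality in each Fourier mode,
\[
M_j\big(D(\p_j+\dots+\p_k)\big)\le C\sum_{i\le k}(\p_i,C_i^{-1}\p_i).
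\]
For small $\delta$ the supremum is therefore at most $10\sum_{j\le k}\delta_jM_j(\eta)\le14\delta M_k(\eta)$. We also obtain $\tilde g_k^X(D\p)\le\frac18(\p,C_k^{-1}\p)$.

(b) Completing the square yields
\begin{equation}\label{square}
\E_k^0e^{2\tilde g_k^X(\eta+\xi)}=e^{2g_{k:k+1}^X(\eta)}\,\E_k^0e^{2\tilde g_k^X(\xi)}.
\end{equation}
By induction, $\tilde g_k^X$ and $g_{k:k+1}^X$ depend only on the values of $\eta$ within distance $(d+2)L^k$ of $X$. If $\dist(X,X')>r_{k+1}$, the expectations in \eqref{square} for $X\cup X'$ factorise, by the choice of $r_0$. So (b) follows by induction.

(c) By the last bound in the proof of (a), $\E_k^0e^{2\tilde g_k^X(\xi)}\le\exp(4\E_k^0\tilde g_k^X(\xi))$. By \eqref{up} we have $\E_k^0|\nabla^\alpha\xi(x)|^2\le CL^{-k(d+2|\alpha|)}$ for $|\alpha|\le d+1$. With a cut-off $\chi$ for $X$ we get
\[
\E_k^0\tilde g_k^X(\xi)\le14\delta\,\E_k^0M_k(\chi\xi)\le C\delta|X|_k .
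\]
Now combine \eqref{square}, Lemma~\ref{L:dens} and the Cauchy-Schwarz inequality.
\end{proof}

\subsection{Norms}
Let $h_k=2^kh$ and
\[
|\eta|_{k,X}=h_k^{-1}L^{kd/2}\max\Big(\max_{x\in X}|\eta(x)|,\ L^k\max_{x\ne y\in X}\frac{|\eta(x)-\eta(y)|}{|x-y|}\Big).
\]
By the discrete Sobolev inequality on cubes of radius $L^k$, we can fix $h\ge1$ so large that
\begin{equation}\label{sob}
|\eta|_{k,X}^2\le20^{-d}\delta_kM_k^X(\eta).
\end{equation}
For $x\in X$ we also write $\eta(x)$ for the constant field with this value. The definition gives
\begin{equation}\label{gain}
|\eta|_{k,X}\le2L^{-d/2}|\eta|_{k+1,X},\qquad
|\eta-\eta(x)|_{k,X}\le2L^{-d/2-1}|\eta|_{k+1,X}\quad\text{if $X$ is small}.
\end{equation}
The first inequality holds for all $X$.

For a function $\Psi$ of $\eta|_X$ let $|\Psi|_{k,X,\eta}=\sum_{r=0}^3\frac1{r!}\|\partial^r\Psi(\eta)\|$, where multilinear forms are normed by means of $|\cdot|_{k,X}$. By the Leibniz rule this seminorm is submultiplicative. It decreases in $k$ and in $X$. Finally, set
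\[
\|\Psi\|_{k,X}=\sup_\eta e^{-g_k^X(\eta)}|\Psi|_{k,X,\eta},\qquad
\|K\|_k=\sup_B\sum_{X\cap B\ne\emptyset}\Theta^{|X|_k}\|K(X)\|_{k,X},
\]
where $B$ runs over all cubes of side $L^k$. Note that $\|K\|_0\le3h^3\|K\|$.

\subsection{Definition of the renormalisation map}
Let $K$ be an activity on $k$-polymers that is translation invariant on small polymers, and let $q_k$ be a quadratic form on $\Vc$. On $T_N$ assume $k<n$. Put $\Phi(X,\eta)=\E_k^qK(X,\eta+\xi)$. By Lemma~\ref{L:reg}(c),
\begin{equation}\label{Phi}
|\Phi(X)|_{k,X,\eta}\le4^{|X|_k}\|K(X)\|_{k,X}\,e^{g_{k:k+1}^X(\eta)}.
\end{equation}
The relevant part of a small polymer is
\[
J(X,\eta)=\Phi(X,0)+\partial\Phi(X,0)\eta+\frac1{2|X|}\sum_{x\in X}\partial^2\Phi(X,0)(\eta(x),\eta(x)).
\]
Let $e_k'+\ell_k+\frac12\pi_k$ be the decomposition into constant, linear and quadratic parts of the restriction of $\sum_{X\ni0\text{ small}}|X|^{-1}J(X,\cdot)$ to constant fields. Translation invariance gives, on $T_N$,
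\begin{equation}\label{sumJ}
\sum_{X\text{ small}}J(X,\eta)=\sum\big(e_k'+\ell_k(\eta)+\tfrac12\pi_k(\eta)\big).
\end{equation}
Averaging the base point $0$ over a cube of side $L^k$ shows that
\[
\sum_{X\ni0\text{ small}}|X|^{-1}\|K(X)\|_{k,X}\le\Theta^{-1}L^{-kd}\|K\|_k .
\]
Put $c_k=\E_k^qq_k(\xi(0))$, $e_k=e_k'-\frac12c_k$ and $\eps_k=\max(\|K\|_k,h_k^2|q_k|)$. For large $\Theta$ we obtain
\begin{equation}\label{rel}
|e_k|\le CL^{-kd}\eps_k,\qquad|\ell_k|\le CL^{-kd/2}\eps_k,\qquad h_k^2|\pi_k|\le\tfrac14\|K\|_k .
\end{equation}

For small $X$ define
\[
H(X)=-J(X,\eta)-\tfrac12\1_{|X|=1}\sum_{x\in X}\big(q_k(\eta(x)+\xi(x))-q_k(\eta(x))-c_k\big).
\]
The new activity $K_+=\mathbf S_k(q,q_k,K)$ is given on $(k+1)$-polymers $Y$ by
\begin{equation}\label{map}
K_+(Y,\eta)=\E_k^q\sum_{(\mathcal P,\mathcal P')}\ \prod_{X\in\mathcal P}K(X,\eta+\xi)\prod_{X\in\mathcal P'}(e^{H(X)}-1).
\end{equation}
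Here $\mathcal P$ is a family of $k$-polymers at mutual distance greater than $r_k$, $\mathcal P'$ is an arbitrary set of small polymers, and the union of all members of $\mathcal P$ and $\mathcal P'$ is $Y$. The map commutes with all translations.

On $T_N$, expand $\Xi_k(K)(\eta+\xi)\prod_{X\text{ small}}e^{H(X)}$ and split the union of the polymers in each term into $r_{k+1}$-components. By the finite range property, the expectation equals $\Xi_{k+1}(K_+)(\eta)$. With \eqref{sumJ} and $q_{k+1}=q_k-\pi_k$ this reads
\begin{equation}\label{step}
\E_k^q\big[e^{-\frac12\sum q_k(\eta+\xi)}\Xi_k(K)(\eta+\xi)\big]=e^{N^de_k+\sum\ell_k(\eta)}\,e^{-\frac12\sum q_{k+1}(\eta)}\,\Xi_{k+1}(K_+)(\eta).
\end{equation}

\subsection{Properties of the renormalisation map}

\begin{proposition}\label{P:map}
If $L$ and then $\Theta$ are large, there is $\eps_*>0$ such that $\mathbf S_k$ is holomorphic on $\{|q|<\eps_*,\ \eps_k<\eps_*\}$ and satisfies $\|K_+\|_{k+1}\le\frac14\eps_k$ there.
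\end{proposition}

\begin{proof}
\emph{Step 1: boundedness.} By \eqref{Phi},
\[
|H(X)|_{k,X,\eta}\le\mathsf a(X)\big(1+|\eta|_{k,X}^2+|\eta+\xi|_{k,X}^2\big),\qquad
\mathsf a(X)=C\|K(X)\|_{k,X}+C\1_{|X|=1}L^{-kd}h_k^2|q_k| .
\]
For this estimate only, partition the lattice into boxes $B$ with sides between $L^k/2$ and $L^k$, and assign each small polymer to one box that it meets. The numbers $\mathsf a(X)$ assigned to one box sum to at most $C\eps_k$, which we may assume to be at most $\frac12$.

Call a non-empty set of small polymers assigned to the same box a \emph{bundle}. Consider a bundle with $l$ members and union $X_B$, and put $t=|\eta|_{k,X_B}^2+|\eta+\xi|_{k,X_B}^2$. The product of its factors $e^{H(X)}-1$ has seminorm at most
\[
(1+t)^le^{1+t}\prod_X\mathsf a(X)\le e^{2t}\cdot e^2\,l!\prod_X\mathsf a(X).
\]
Give the bundle the weight $e^2\,l!\prod_X\mathsf a(X)$. The total weight of all bundles of one box is at most $e^2\sum_{l\ge1}(C\eps_k)^l\le C'\eps_k$. Give a member $X$ of $\mathcal P$ the weight $\|K(X)\|_{k,X}$.

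Each term of \eqref{map} now corresponds to a set of distinct \emph{objects}, namely polymers and bundles. This set is connected when objects at distance at most $r_{k+1}$ are joined. By \eqref{sob} and bounded overlap, $2\sum_B|\eta|_{k,X_B}^2\le\delta_kM_k^Y(\eta)$. By Lemma~\ref{L:reg}(b), the seminorm of the integrand is thus at most the product of the weights times
\[
\exp\big(\tilde g_k^Y(\eta+\xi)+\delta_kM_k^Y(\eta)\big).
\]
By Lemma~\ref{L:reg}(c), the term has $\|\cdot\|_{k+1,Y}$-norm at most $4^{|Y|_k}$ times the product of the weights.

Covering numbers are subadditive. We therefore multiply the weight of an object $O$ by $\Theta^{|O|_{k+1}}4^{|O|_k}$ and call the result $\mathsf w(O)$. Then $\|K_+\|_{k+1}$ is bounded by the supremum, over cubes $B'$ of side $L^{k+1}$, of the sum of $\prod_O\mathsf w(O)$ over connected sets of objects meeting $B'$. For $\Theta\ge16e$, \eqref{geo} gives
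\[
\sum_{O\cap B'\ne\emptyset}\mathsf w(O)e^{|O|_{k+1}}\le CL^d\Theta\eps_k .
\]
Hence, for small $\eps_k$, the same sum over the objects joined to a given $O'$ is at most $|O'|_{k+1}$. By induction on the depth of a spanning tree, the sum of $\prod_O\mathsf w(O)$ over connected sets containing $O'$ is at most $\mathsf w(O')e^{|O'|_{k+1}}$.

It follows that $\|K_+\|_{k+1}\le1$ on a ball whose radius is independent of $k$ and $N$. Each $K_+(Y,\eta)$ is holomorphic in $(q,q_k,K)$. Together with boundedness, this shows that $\mathbf S_k$ is holomorphic.

\emph{Step 2: linearisation.} We have $\mathbf S_k(q,0,0)=0$. The term linear in $q_k$ vanishes, since $\E_k^q\xi=0$ and by the choice of $c_k$. The term linear in $K$ equals $\Phi(X)$ on large $k$-polymers, $\Phi(X)-J(X)$ on small ones, and $0$ on all other sets. By \eqref{geo} and \eqref{Phi}, large polymers contribute at most $16L^d\Theta^{-1}\|K\|_k$ to its norm.

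Let $X$ be small. Then $\Phi-J$ is the sum of the third order Taylor remainder of $\Phi$ at $0$ and the average over $x\in X$ of
\[
\tfrac12\partial^2\Phi(X,0)\big(\eta-\eta(x),\eta+\eta(x)\big).
\]
By \eqref{gain} these two parts gain factors $CL^{-3d/2}$ and $CL^{-d-1}$, respectively. We have $3d/2\ge d+1$, and $g_{k:k+1}^X(t\eta)\le g_{k:k+1}^X(\eta)$ for $0\le t\le1$. Therefore
\[
|\Phi-J|_{k+1,X,\eta}\le CL^{-d-1}(1+|\eta|_{k+1,X})^3e^{g_{k:k+1}^X(\eta)}\|K(X)\|_{k,X}
\le CL^{-d-1}e^{g_{k+1}^X(\eta)}\|K(X)\|_{k,X},
\]
where the last step uses \eqref{sob}. Small polymers thus contribute at most $CL^{-1}\|K\|_k$.

Choose $L$ and $\Theta$ so that the linear part has norm at most $\frac18$. By Step 1 and Cauchy's estimate the remainder is at most $C_{L,\Theta}\eps_k^2$. This proves the claim.
\end{proof}

\section{Fine-tuning of the Initial Conditions}\label{S:tune}

From now on constants may depend on $L$ and $\Theta$.

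\begin{proof}[Proof of Theorem~\ref{T:abs}]
\emph{The flow on $\Z^d$.} Consider sequences $z=(q_k,K_{k+1})_{k\ge0}$ with translation invariant $K_k$. Let $\|z\|$ be the supremum of all the numbers $2^kh_k^2|q_k|$ and $2^k\|K_k\|_k$. Given $K_0=K$, define
\[
\mathcal T(K,z)=\Big(\sum_{j\ge k}\pi_j(q_0,K_j),\ \mathbf S_k(q_0,q_k,K_k)\Big)_{k\ge0}.
\]
By \eqref{rel} and Proposition~\ref{P:map}, $\mathcal T$ is holomorphic on a fixed ball and satisfies $\|\mathcal T(K,z)\|\le\frac12\max(\|K\|_0,\|z\|)$. In particular its derivative at the origin has norm at most $\frac12$. By Cauchy's estimate, $\mathcal T(K,\cdot)$ is a uniform contraction on a smaller ball.

The fixed point depends holomorphically on $K$, is real for real $K$, and satisfies $\|z\|\le\|K\|_0$. It obeys $q_{k+1}=q_k-\pi_k$. We define
\[
q=q_0,\qquad e=\sum_ke_k,\qquad\ell=\sum_k\ell_k .
\]
By \eqref{rel} these are holomorphic and bounded by $C\|K\|$.

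\emph{The flow on $T_N$.} With the same $q$ and $q_k$, put $K_0^N=K^N$ and $K_{k+1}^N=\mathbf S_k(q,q_k,K_k^N)$ for $k<n$. Formula \eqref{map} involves only subsets of $Y$. For $k<n$, the covariances of $\xi$ on $T_N$ and on $\Z^d$ coincide on sets of diameter less than $N/4$. By induction, $K_k^N=K_k$ on such sets. In particular $e_k,\ell_k,\pi_k$ are the same for both flows. Proposition~\ref{P:map} gives $\|K_k^N\|_k\le C2^{-k}\eps$.

Iterating \eqref{step}, we find that the left side of \eqref{rep} equals
\[
\exp\Big(\sum_{k<n}\Big(N^de_k+\sum\ell_k(\eta)\Big)\Big)\,\E_n^q\Psi(\eta+\xi),\qquad
\Psi(\eta)=e^{-\frac12\sum q_n(\eta)}\,\Xi_n(K_n^N)(\eta).
\]
Since $|T_N|_n\le C$, Lemma~\ref{L:reg}(b) gives $|\Xi_n(K_n^N)-1|\le C2^{-n}\eps\exp(g_n^{T_N})$. Moreover, $|\sum q_n(\eta)|\le C2^{-n}\eps\,\delta_nM_n(\eta)$. Hence $|\Psi-1|\le C2^{-n}\eps\exp(\tilde g_n^{T_N})$. By Lemma~\ref{L:reg}(a) and (c),
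\[
|\E_n^q\Psi(\eta+\xi)-1|\le C2^{-n}\eps\,e^{C\|\eta\|_N^2}.
\]
By \eqref{rel}, the terms with $k\ge n$ that are missing from the exponent sum to at most $C2^{-n}\eps(1+\|\eta\|_N)$. This proves \eqref{rep} with $a=\ln2/\ln L$.
\end{proof}

\section{Proofs of the Main Results}\label{S:proofs}

The set $\Sc$ is open by Lemma~\ref{L:stab}. Finitely many of the balls considered in Section~\ref{S:emb} cover a neighbourhood $\Omega'$ of $\bar\Omega$. So Proposition~\ref{P:emb} applies uniformly in $F\in\Omega'$. We take $\eps$ small there. As $\beta\to\infty$ we may let $\eps\to0$.

\subsection{The free energy}

\begin{proof}[Proof of Theorem~\ref{T:main}(i), (ii) and of Theorem~\ref{T:compl}]
With $q=q(K)$ define
\[
\hat e_N(K)=e(K)+N^{-d}\ln\E^0e^{\frac12\sum q(D\p)}=e(K)-\frac1{2N^d}\sum_{p\ne0}\ln\det\big(\hat\Ac_0(p)^{-1}\hat\Ac_q(p)\big),
\]
where $p$ runs over the dual torus. These functions are holomorphic and bounded by $C\|K\|$. As Riemann sums they converge uniformly to a holomorphic limit $\hat e$.

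Use Proposition~\ref{P:emb}(b) with $f=0$, and then Theorem~\ref{T:abs} for $K_{P,G}$ and $K^N(\cdot,\cdot+\bar G)$ with $\eta=0$. This gives
\begin{equation}\label{free}
\Zc_N(P,G,0)=Z_N^Q\exp\big(-\tfrac12N^dQ(\bar G)+N^d\hat e_N(K_{P,G})\big)\big(1+O(\eps N^{-a})\big).
\end{equation}
Thus $N^{-d}\ln\Zc_N(P,G,0)$ is holomorphic in $P$ and converges uniformly for $\|P\|_\beta<\eps_1$ and $|\bar G|\le1$. By Proposition~\ref{P:emb}(a), the limit is smooth in $(P,G)$ and holomorphic in $P$.

For $|t|\le1$ the function $P=e^{-(\beta+t)U}-e^{-\beta U}$ satisfies $\|P\|_\beta\le|t|$ and is holomorphic in $t$. In view of \eqref{scale} this proves (i).

For $P=0$ we obtain
\begin{equation}\label{W}
\begin{split}
\beta W_\beta(F+G/\sqrt\beta)={}&\beta U(\bar F)+\sqrt\beta\,\partial U(\bar F)\bar G+\tfrac12Q(\bar G)-\hat e(K_{0,G})\\
&+\frac m2\ln\frac\beta{2\pi}+\frac12\int\ln\det\hat\Ac_F(p)\frac{dp}{(2\pi)^d}.
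\end{split}
\end{equation}
The function $G\mapsto\hat e(K_{0,G})$ and its first two derivatives are $O(\eps)$. Evaluating \eqref{W} and its derivatives at $G=0$ proves (ii).

Under the hypothesis of Theorem~\ref{T:compl}(i), Cauchy's estimate gives $|U(z+\bar G)-U(z)|\le C|G|(1+U(z))$ for small complex $G$. Hence $P=e^{-(\beta+t)U(\cdot+\bar G)}-e^{-\beta U}$ is holomorphic near $(t,G)=0$, with $\|P\|_\beta\le C(|t|+\beta|G|)$. This gives joint analyticity.

Under the hypothesis of Theorem~\ref{T:compl}(ii), the derivatives of $e^{-\beta U}$ up to order $r+1$ are bounded by $C_\beta e^{-(\beta-1/2)U_0}$. Since $\ln(1+U_0)$ is uniformly continuous, their translates by small $\bar G$ are bounded in $\|\cdot\|_\beta$. So $G\mapsto e^{-\beta U(\cdot+\bar G)}-e^{-\beta U}$ is $C^r$ near $0$ in this norm. Uniform convergence of holomorphic functions implies convergence of their derivatives, and the chain rule completes the proof.
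\end{proof}

\subsection{Strict quasiconvexity}

\begin{proof}[Proof of Theorem~\ref{T:main}(iii)]
Let $\mathcal R=\mathcal R(\bar F,\cdot)$ be as in the proof of Lemma~\ref{L:stab}, let $\omega'=\omega/4$, and put
\[
\Upsilon(G)=\inf_{N}\inf_{\p\in\Xc_N}N^{-d}\sum(\mathcal R-\omega'V)(\bar G+D\p).
\]
This function is upper semicontinuous and satisfies $\Upsilon(G)\le(\mathcal R-\omega'V)(\bar G)$. By \eqref{stab2}, $\Upsilon(0)=0$. We claim that
\begin{equation}\label{qc}
\int\Upsilon(\partial\phi)\,dx\ge0 .
\end{equation}
First let $\phi$ be compactly supported and piecewise affine, with gradient $G_i$ on the simplex $S_i$. Given periodic fields $\p_i$, define $w(x)=M\phi(x/M)+\p_i(x)$ on $MS_i$, and $w=0$ outside these sets. Then $Dw$ is bounded uniformly in $M$, and it equals $\bar G_i+D\p_i$ on $MS_i$ except at $O(M^{d-1})$ sites. Apply \eqref{stab2} to $w$, divide by $M^d$, let $M\to\infty$, and optimise over the $\p_i$. This gives \eqref{qc}. The general case follows by piecewise affine interpolation, upper semicontinuity and Fatou's lemma.

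It now suffices to show that, for large $\beta$ and all $G\in\R^{m\times d}$,
\begin{equation}\label{pt}
W_\beta(F+G)-W_\beta(F)-\partial W_\beta(F)G\ge\Upsilon(G)+cV(G).
\end{equation}
Fix a small $r>0$. For $|G|\le r$, part (ii) on $\Omega'$ shows that the left side is at least $\mathcal R(\bar G)-o(1)|G|^2$. This gives \eqref{pt} for such $G$.

For arbitrary $G$, the definition of $\Upsilon$ gives
\[
\sum U(\bar F+\bar G+D\p)\ge N^d\big(U(\bar F)+\partial U(\bar F)\bar G+\Upsilon(G)\big)+\omega'\sum V(\bar G+D\p).
\]
Since $V$ is comparable to a convex function, half of the last term is at least $cN^dV(G)$ by Jensen's inequality. For the other half, integration along a spanning tree gives $\int e^{-\frac12\beta\omega'\sum V(\bar G+D\p)}d\p\le N^{dm/2}$ for large $\beta$. Hence
\[
W_\beta(F+G)\ge\CB(F)+\partial\CB(F)G+\Upsilon(G)+cV(G).
\]
By (ii), replacing $\CB$ by $W_\beta$ on the right costs $o(1)(1+|G|)$. For $|G|\ge r$ this is absorbed by the last term.
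\end{proof}

\subsection{The scaling limit}

\begin{proof}[Proof of Theorem~\ref{T:main}(iv)]
Take $P=0$, and let $\ell$ and $q$ belong to the real activity $K=K_{0,0}$.

We first identify $q$. Fix a matrix $G'$ and let $G=\pm N^{-d/2}G'$. Apply Theorem~\ref{T:abs} to $K$ and $K^N$ with $\eta=\bar G$, for which $\|\eta\|_N=|\bar G'|$. Since $\sum q(\bar G+D\p)=N^dq(\bar G)+\sum q(D\p)$, we get
\[
\Zc_N(0,G,0)=Z_N^Q\exp\big(-\tfrac12(Q-q)(\bar G')+N^d\ell(\bar G)+N^d\hat e_N(K)\big)(1+o(1)).
\]
Comparing with \eqref{free} and adding the results for the two signs yields
\[
N^d\big(\hat e_N(K_{0,G})+\hat e_N(K_{0,-G})-2\hat e_N(K)\big)\to q(\bar G').
\]
The functions $G\mapsto\hat e_N(K_{0,G})$ are bounded in $C^3$ and converge. So the left side tends to the second derivative of $\hat e(K_{0,G})$ at $0$ in the direction $G'$. By \eqref{W},
\begin{equation}\label{hess}
\partial^2W_\beta(F)(G',G')=(Q-q)(\bar G').
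\end{equation}

Now let $u$ be $f_N/\sqrt\beta$ minus its mean. For large $N$ we have $|u|_\infty\le c/N$. By \eqref{scale}, the Laplace transform in (iv) equals $\Zc_N(0,0,u)/\Zc_N(0,0,0)$. Put
\[
\eta=(\tau Du,u),\qquad u'=u+D^*q\eta,\qquad\eta'=\eta+D\Ac_q^{-1}u'.
\]
Let $\Psi(\zeta)=e^{-\frac12\sum q(\zeta)}\Xi(K^N)(\zeta)$, with $K^N$ from Proposition~\ref{P:emb}(b) for the source $u$. Completing the square gives
\[
\E^0\big[e^{(u,\p)}\Xi(K^N)(\eta+D\p)\big]=\E^0\big[e^{\frac12\sum q(D\p)}\big]\,e^{\frac12\sum q(\eta)+\frac12(u',\Ac_q^{-1}u')}\,\E^q\Psi(\eta'+D\p).
\]

At the frequency $2\pi k/N$ the Fourier sum of $u$ is $\beta^{-1/2}N^{(d-2)/2}(\hat f(k)+o(1))$. Since $f$ is smooth, it is bounded by $C_rN^{(d-2)/2}|k|^{-r}$ for every $r$. The Fourier sum of $u'-u$ carries an additional factor $O(|k|/N)$. Moreover $N^2\hat\Ac_q(2\pi k/N)\ge c|k|^2$, and by \eqref{hess} this matrix converges to the symbol of $\mathcal C^{-1}$.

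It follows that $\sum q(\eta)\to0$, that $\|\eta'\|_N$ is bounded, and, by dominated convergence, that
\[
(u',\Ac_q^{-1}u')\to\beta^{-1}(f,\mathcal Cf).
\]
Since $\sum\eta'=0$, Theorem~\ref{T:abs} gives $\E^q\Psi(\eta'+D\p)=e^{N^de}(1+o(1))$. Finally $(u,u)\to0$. Dividing by \eqref{free} with $P=0$ and $G=0$ completes the proof.
\end{proof}

\end{document}
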